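\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Mutation invariance of mod 2 singular instanton homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Kronheimer and Mrowka's singular instanton homology over the field of two elements is invariant under Conway mutation, and also under mutation along separating twice-punctured tori and surfaces of genus two.
We keep all holonomy perturbations away from the mutation surface, so that the generators form a fiber product over its traceless character variety, on which the mutation acts trivially.
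An orbifold cobordism then promotes the resulting bijection of generators to an isomorphism of chain complexes.
It follows that Conway mutation preserves every page of the mod 2 spectral sequence from Khovanov homology, as well as Kronheimer and Mrowka's concordance invariants $z^\natural$ and $f_r$.
For links, the invariance fails in every other characteristic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Kronheimer and Mrowka use gauge theory to assign groups $I^\natural(K)$ and $I^\sharp(K)$ to a link $K$ in $S^3$ \cite{KM1,KM2}.
These groups, the reduced and unreduced singular instanton homology, are the limits of spectral sequences that start from Khovanov homology.

A basic question about any link invariant is whether it can see \emph{Conway mutation}, in which one removes a ball whose boundary meets the link in four points, rotates the ball by $\pi$, and puts it back.
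The Alexander and Jones polynomials cannot.
Bloom and Wehrli proved that Khovanov homology over $\F$ cannot either \cite{Bloom,Wehrli2}, although over other fields it distinguishes some mutant links \cite{Wehrli1}; see \cite{KWZ} for recent work in this direction.
Zibrowius proved that $\delta$-graded link Floer homology over $\F$ is mutation invariant \cite{Zibrowius}.
In gauge theory, Ruberman used an orbifold cobordism to show that mutation along a closed surface of genus two preserves the mod 2 instanton homology of a homology sphere \cite{Ruberman2}.
None of these results decides the question for singular instanton homology, and as far as we know it has remained open.
We prove:

\begin{theorem}
\label{thm:conway}
If links $K$ and $K'$ in $S^3$ are related by a Conway mutation, then there are isomorphisms of relatively $\Z/4$-graded vector spaces
\[
I^\natural(K;\F)\cong I^\natural(K';\F),\qquad
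I^\sharp(K;\F)\cong I^\sharp(K';\F),
\]
where the base point is carried along by the mutation.
For knots, the first isomorphism preserves the absolute $\Z/4$-grading.
\end{theorem}

\begin{remark}
Theorem \ref{thm:conway} is false over every field of characteristic different from two (see Section \ref{ssec:split}).
The counterexample is a two-component link.
We do not decide what happens for knots over such fields.
\end{remark}

Conway mutation is one of three operations to which our argument applies.

\begin{definition}
A \emph{symmetric surface} is a closed oriented surface $\Sigma$ of genus $g$ with $n$ marked points, where $(g,n)$ is $(0,4)$, $(1,2)$, or $(2,0)$, together with an orientation-preserving involution $\tau$ that permutes the marked points freely and has quotient $S^2$.
\end{definition}

Singular instanton homology is defined for triples $(Y,K,\omega)$, where $K$ is a link or trivalent graph in a closed 3-manifold $Y$ and $\omega$ is a 1-manifold that specifies a bundle.
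The triple must contain a \emph{nonintegral} surface, which rules out reducible flat connections; we review these notions in Section \ref{sec:review}.
Suppose $\Sigma\subset Y$ is a separating symmetric surface that misses $\omega$ and meets $K$ transversely in its marked points.
Write
\[
Y=M_1\cup(\Sigma\times[-1,1])\cup M_2.
\]
Regluing $M_2$ by $\tau$ gives the \emph{mutant} $(Y',K',\omega')$.
Our main result holds at the level of chain complexes:

\begin{theorem}
\label{thm:main}
Suppose $M_1$ contains a nonintegral surface.
Then, for suitable metrics and perturbations, the singular instanton chain complexes of $(Y,K,\omega)$ and $(Y',K',\omega')$ over $\F$ are isomorphic.
If $K$ is a link, the isomorphism preserves the relative $\Z/4$-grading.
\end{theorem}

For $I^\natural(Y,K)$ and $I^\sharp(Y,K)$ the nonintegral surface lies in a small ball, so the hypothesis holds once we name the two sides appropriately.

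Our starting point is the method of Hedden, Herald, and Kirk \cite{HHK} and Boozer \cite{Boozer} for finding generators of these complexes.
They cut along a four-punctured sphere and a twice-punctured torus, respectively, and they place the holonomy perturbation away from the cut.
They choose it so that every critical point is irreducible along the surface.
The generators are then intersection points of two Lagrangians in the traceless character variety of the surface.
They use this description to count generators.
We use it for a different purpose: both of their surfaces are symmetric, and $\tau$ acts as the identity on both character varieties, so mutation does not change the intersection.
In Section \ref{sec:nondegeneracy} we show that such perturbations exist for arbitrary $M_1$ and $M_2$.
This step is close to the transversality theorems of Herald \cite{Herald} and Herald and Kirk \cite{HK}.

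To compare the differentials we adapt Ruberman's cobordism to singular connections.
The cobordism, and the strategy of showing that its flat connections give the leading term of a chain map, are taken from \cite{Ruberman2}.
Each generator extends over the cobordism in exactly two ways, which are exchanged by a free involution of the moduli spaces.
We count orbits of this involution, and this is where we need to work mod 2.

The cobordism is a product away from $\Sigma$, so it is compatible with constructions performed inside $M_1$ and $M_2$.
From this we obtain:

\begin{theorem}
\label{thm:spectral}
For Conway mutant links, the Kronheimer--Mrowka spectral sequences from Khovanov homology to singular instanton homology over $\F$, reduced or unreduced, are isomorphic from the $E_2$ page onward.
The isomorphism preserves the relative homological grading.
\end{theorem}

Kronheimer and Mrowka also define versions of their theory with coefficients in a local system $\Gamma$ over a Laurent polynomial ring of characteristic two \cite{KM4}.
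From the reduced version they extract concordance invariants: a fractional ideal $z^\natural(K)$ and a family of real-valued homomorphisms $f_r(K)$ \cite{KM5}.
We prove:

\begin{theorem}
\label{thm:local}
If $K$ and $K'$ are Conway mutant knots, then $I^\sharp(K;\Gamma)\cong I^\sharp(K';\Gamma)$ and $I^\natural(K;\Gamma)\cong I^\natural(K';\Gamma)$ as modules.
Moreover, $z^\natural(K)=z^\natural(K')$ and $f_r(K)=f_r(K')$ for all $r$.
\end{theorem}

Finally, the genus two case of Theorem \ref{thm:main} applies to the framed instanton homology $I^\sharp(Y)=I^\sharp(Y,\emptyset)$:

\begin{corollary}
\label{cor:surgery}
If $K$ and $K'$ are Conway mutant knots, then $I^\sharp(S^3_{p/q}(K);\F)\cong I^\sharp(S^3_{p/q}(K');\F)$ for every slope $p/q$.
\end{corollary}

\section{Singular instanton homology}
\label{sec:review}

We collect the facts that we need from \cite[Section 3]{KM1}, \cite[Sections 2--4]{KM2}, and \cite[Sections 2--3]{KM3}.
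Graphs are needed only for Theorem \ref{thm:local}.
For graphs we use the theory of \cite{KM3}, with the whole of $Y$ as the marking region.

Let $Y$ be a closed, connected, oriented 3-manifold, viewed as an orbifold with cone angle $\pi$ along $K$.
Let $\omega$ be a 1-manifold that meets $K$ exactly in $\partial\omega$.
By a \emph{connection} we mean an orbifold $SO(3)$-connection with nontrivial isotropy along $K$, together with a lift to $SU(2)$ on $Y-(K\cup\omega)$ whose limiting holonomy around $\omega$ is $-1$.
The limiting holonomy around $K$ is then traceless.
A closed oriented surface is \emph{nonintegral} if it meets $K$ in an odd number of points, or misses $K$ and meets $\omega$ in an odd number of points.
A flat connection on such a surface is irreducible.

To define $I^\natural$, one adds to the link a small meridian at the base point and takes $\omega$ to be an arc joining the meridian to the link.
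To define $I^\sharp$, one first adds a distant unknot and puts the base point there.
In each case a torus around the added meridian is nonintegral.

A \emph{holonomy perturbation} $\pi$ is a gauge-invariant function $f_\pi$ of the holonomies along finitely many thickened loops.
Its gradient is an adjoint-valued 2-form $V(B)$, which is supported on those loops and depends only on the restriction of the connection $B$ to them.
The critical points of the perturbed Chern--Simons functional satisfy $F_B+V(B)=0$.
Their gauge-equivalence classes form a compact set $R_\pi(Y)$.
For a connection $A$ on $\R\times Y$ we put
\[
F_A^\pi=F_A+V(A(t)),
\]
and the trajectories are the solutions of $(F_A^\pi)^+=0$.
If the critical points are irreducible and nondegenerate, then there are arbitrarily small further perturbations that leave the critical set unchanged, vanish near it, and make all trajectories regular.
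The complex $C(Y)$ has basis $R_\pi(Y)$, and its differential counts trajectories of index one.

On a cobordism with cylindrical ends, regularity is achieved by arbitrarily small perturbations on collars of the ends.
Define the \emph{action} $\kappa(A)=(8\pi^2)^{-1}\int\tr(F_A\wedge F_A)$, using the trace-free part of the curvature.
If $A$ and $A'$ have the same limits, then
\begin{equation}
\label{eq:monotone}
\ind A-\ind A'=8(\kappa(A)-\kappa(A')).
\end{equation}
For links this number is a multiple of 4, since adding an instanton changes the index by 8 and adding a monopole changes it by 4.
A bubble lowers the index by at least 2.
Thus regular moduli spaces of dimension zero are finite, and those of dimension one are compactified by once-broken trajectories.

\section{Character varieties}

For a closed connected surface $S$ of genus $g$ with $n$ marked points, let $R(S)$ denote the space of conjugacy classes of $SU(2)$-representations of the punctured surface that are traceless around each puncture.
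The irreducible part $R^*(S)$ is a symplectic manifold of dimension $6g-6+2n$.
Its tangent space at $\rho$ is the orbifold cohomology $H^1(S;\Ad\rho)$, and $H^0(S;\Ad\rho)=H^2(S;\Ad\rho)=0$.

Traces of loops separate the points of $R(S)$, and their differentials span the cotangent spaces of $R^*(S)$.
Both statements remain true if we use only simple closed curves.
Indeed, the identity $\tr(uv)+\tr(uv^{-1})=\tr(u)\tr(v)$ lets us remove self-crossings one at a time.

\subsection{The action of $\tau$ on $R(\Sigma)$}

The following facts are well known; compare \cite{Ruberman1,Ruberman2}.

\begin{lemma}
\label{lem:tau}
Let $(\Sigma,\tau)$ be a symmetric surface.
Then $\tau$ acts as the identity on $R(\Sigma)$.
If $\rho$ is irreducible, then $\tau$ has exactly two lifts $\pm\tilde\tau$ to automorphisms of the corresponding flat $SU(2)$-bundle.
They satisfy $\tilde\tau^2=-1$ and act as the identity on $H^*(\Sigma;\Ad\rho)$.
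\end{lemma}

\begin{proof}
The involution $\tau$ fixes the unoriented isotopy class of every nonperipheral simple closed curve (see \cite[Section 3.4]{FM}).
Peripheral curves all have trace zero, and $\tr u=\tr u^{-1}$.
So $\tau$ preserves the trace of every simple closed curve, and hence acts trivially on $R(\Sigma)$.

Thus a lift $\tilde\tau$ exists.
If $\rho$ is irreducible, the lift is unique up to sign and $\tilde\tau^2=\pm1$.
Suppose $\tilde\tau^2=1$.
Then $\tilde\tau$ acts as $\pm1$ over each fixed point of $\tau$, so $\Ad\rho$ descends to a sphere with $n/2\le2$ punctures.
It therefore has cyclic image, which contradicts irreducibility.
Finally, the action of $\tilde\tau$ on $H^1(\Sigma;\Ad\rho)$ is the derivative of the action of $\tau$ on $R^*(\Sigma)$, and the other cohomology groups vanish.
\end{proof}

\subsection{Twist flows}
\label{ssec:twist}

Let $\gamma$ be a simple closed curve in $S$ that misses the marked points.
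Consider the holonomy perturbation in $S\times[0,1]$ given by $s$ times the trace along $\gamma\times\{1/2\}$.
The two boundary values of a perturbed flat connection differ by Goldman's twist flow along $\gamma$, which is the Hamiltonian flow of the trace of $\gamma$, run for a time proportional to $s$ (see \cite{Goldman} and \cite[Theorem E]{HK}).
This is a calculation in a neighborhood of $\gamma\times[0,1]$, so it is not affected by punctures.
Twist flows preserve stabilizers.

Using curves $\gamma_1,\dots,\gamma_N$ at distinct levels, we obtain a family of homeomorphisms $\psi_s$ of $R(S)$, where $s\in\R^N$.
Given a compact set $Z\subset R^*(S)$, we can choose the curves so that their Hamiltonian vector fields span the tangent spaces along $Z$.
Then $s\mapsto\psi_s(x)$ is a submersion for $x$ near $Z$ and $s$ near 0.
When $n=0$, the same holds for a compact subset of the stratum of noncentral reducibles, which is the smooth part of the symplectic orbifold $U(1)^{2g}/\pm1$.

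\section{Nondegeneracy}
\label{sec:nondegeneracy}

For the rest of the proof of Theorem \ref{thm:main}, we assume that $M_1$ contains a nonintegral surface.
We call a holonomy perturbation \emph{split} if it is the sum of perturbations supported in the interiors of $M_1$ and $M_2$.
A split perturbation is defined on both $Y$ and $Y'$, and its critical points are flat on $\Sigma\times[-1,1]$.

\subsection{Irreducibility along $\Sigma$}

\begin{lemma}
\label{lem:irreducible}
There are arbitrarily small split perturbations $\pi$ for which every point of $R_\pi(Y)$ and of $R_\pi(Y')$ is irreducible on $\Sigma$.
\end{lemma}

\begin{proof}
Since $\tau$ acts trivially on $R(\Sigma)$, it is enough to arrange that no reducible point of $R(\Sigma)$ extends to perturbed flat connections on both $M_1$ and $M_2$.

Choose a Heegaard splitting $M_1=Q\cup_S N$ with $K\cap M_1$ in bridge position.
Here $Q$ is obtained from a collar of $\Sigma$ by attaching $k$ one-handles, and it meets $K$ in $n$ vertical arcs and $m$ trivial arcs.
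The handlebody $N$ meets $K$ in $p$ trivial arcs and $q$ trivial trees with one trivalent vertex each.
The surface $S$ has genus $g+k$ and $n+2m=2p+3q$ marked points, so
\[
\dim R^*(S)=2d,\qquad d=3g-3+n+3k+2m.
\]

The class dual to $\omega$ vanishes on $N-K$, which has the homotopy type of a graph.
It also vanishes on $Q-K$, because $\omega$ misses $\Sigma$.
We may therefore describe flat connections on each piece by $SU(2)$-representations.
The two descriptions over $S$ differ by a sign character.
This acts on $R^*(S)$ by a diffeomorphism, which we absorb into the restriction map for $N$.

The fundamental group of $S-K$ surjects onto those of $N-K$, $Q-K$, and $M_1-K$.
So flat connections on these spaces are determined by their restrictions to $S$.
Those on $M_1$ are irreducible and form a compact set $Z\subset R^*(S)$.
The representation space of $N$ is $SU(2)^{g+k}\times(S^2)^p\times SO(3)^q$, so its irreducible characters form a submanifold $L\subset R^*(S)$ of dimension $d$.
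A representation for $Q$ consists of a representation for $\Sigma$ and a point of $SU(2)^k\times(S^2)^m$.
The reducible representations for $\Sigma$ form a set of dimension $2g+2$.
Let $\mathcal B\subset R^*(S)$ be the set of characters that extend over $Q$ and are reducible on $\Sigma$.
It is semialgebraic, and
\begin{equation}
\label{eq:count}
\dim\mathcal B\le(2g+2)+3k+2m-3=d+(2-g-n).
\end{equation}

Perturb in a collar of $S$ as in Section \ref{ssec:twist}.
For small $s$, compactness shows that all perturbed flat connections on $M_1$ lie near $Z$.
Those that are reducible on $\Sigma$ correspond to points of $\psi_s(L)\cap\mathcal B$.
By Sard's theorem, for almost every small $s$ the manifold $\psi_s(L)$ is transverse to all strata of $\mathcal B$.
If $(g,n)$ is $(0,4)$ or $(1,2)$, then $2-g-n<0$, so the intersection is empty and we are done.

Suppose $(g,n)=(2,0)$.
By (\ref{eq:count}) the intersection is countable.
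It misses the part of $\mathcal B$ that is central on $\Sigma$, which has smaller dimension.
Thus the reducible characters of $\Sigma$ that extend over $M_1$ form a countable compact subset $E_1$ of the 4-dimensional stratum of noncentral reducibles.
Let $E_2$ be the set of points in this stratum that extend to flat connections on $M_2$.
This set is semialgebraic.
It is isotropic, because the image of $H^1(M_2;\Ad\rho)$ in $H^1(\Sigma;\Ad\rho)$ is isotropic.
So $\dim E_2\le2$.
By Section \ref{ssec:twist}, a generic small twist perturbation in a collar of $\partial M_1$ moves $E_1$ off $E_2$.
\end{proof}

\subsection{Generating sets}

\begin{theorem}
\label{thm:generators}
There are arbitrarily small split perturbations $\pi$ for which all points of $R_\pi(Y)$ and $R_\pi(Y')$ are nondegenerate and irreducible on $\Sigma$.
For such a perturbation, regluing by $\tilde\tau$ defines a bijection
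\[
R_\pi(Y)\to R_\pi(Y'),\qquad a\mapsto a^\tau.
\]
\end{theorem}

\begin{proof}
Start with a perturbation from Lemma \ref{lem:irreducible}.
By compactness, the conclusion of that lemma persists under small split changes.

Let $B$ be a critical point, and let $v$ be a solution of the linearized equation at $B$.
Suppose that the derivative along $v$ of every split perturbation vanishes.
We claim that $v$ is tangent to the gauge orbit.
The connection $B$ is irreducible on each $M_i$, since it is irreducible on $\Sigma$.
At an irreducible connection, holonomy functions detect every tangent vector that is not tangent to the gauge orbit (see \cite[Section 3]{KM1}).
Hence $v=d_B\xi_i$ on $M_i$ for some sections $\xi_i$.
On $\Sigma\times[-1,1]$ the connection is flat and $d_Bv=0$, so $\xi_1$ extends over this collar as a primitive of $v$.
On $\partial M_2$ the difference $\xi_1-\xi_2$ is parallel, and therefore zero.
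This proves the claim.

The unit vectors in the kernels of the Hessians, taken over all critical points of $Y$ and $Y'$, form a compact set.
By the claim, there are finitely many split perturbations $f_1,\dots,f_N$ whose differentials span the dual of each kernel.
The critical points for $f_\pi+\sum s_jf_j$, with $s$ small, then form a manifold that is cut out transversely.
A regular value of its projection to the parameter $s$ gives the required perturbation.

A critical point on $Y$ is obtained by gluing perturbed flat connections on $M_1$ and $M_2$ that have the same image in $R^*(\Sigma)$.
The gluing map is unique up to sign, and the sign is absorbed by the gauge transformation $-1$ on $M_2$.
Thus $R_\pi(Y)$ is the fiber product $R_\pi(M_1)\times_{R(\Sigma)}R_\pi(M_2)$.
By Lemma \ref{lem:tau}, the set $R_\pi(Y')$ is the same fiber product.
\end{proof}

We fix such a perturbation $\pi$ from now on.

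\section{The cobordism $W$}

\subsection{Connections on $W$}

Let $\Delta$ be the strip $\R\times[-1,1]$ with an orbifold point of order two at the origin, and let $t$ be the first coordinate.
Give $\Delta$ an orbifold metric that is Euclidean outside the disk of radius $1/4$.
Let $\tilde\Delta$ be its double cover branched at the origin, with covering involution $\sigma$.
Choose a $\tau$-invariant orbifold metric on $\Sigma$, and define
\[
X=(\Sigma\times\tilde\Delta)/(\tau\times\sigma).
\]
Away from the origin, $X\to\Delta$ is a fiber bundle with fiber $\Sigma$ and monodromy $\tau$.
It is a product over each side $\R\times\{\pm1\}$, so we can form
\[
W=(\R\times M_1)\cup X\cup(\R\times M_2).
\]
We choose the gluing so that the end $t\to-\infty$ is a cylinder on $Y$.
The end $t\to+\infty$ is then a cylinder on $Y'$.
We use product metrics on $\R\times M_i$.

The marked points of $\Sigma$ sweep out a smooth surface in $X$, which joins with $\R\times(K\cap M_i)$ to give a cobordism from $K$ to $K'$.
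Each fixed point of $\tau$ gives an isolated cone point of $W$, modeled on $\R^4/\pm1$ and disjoint from that cobordism.

The double cover $\Sigma\times\tilde\Delta\to X$ determines a flat real orbifold line bundle on $X$.
We extend it trivially over $\R\times M_i$ to a line bundle $\alpha$ on $W$.
The bundle $\alpha$ is nontrivial at the cone points.
It is trivial on each end, and we fix trivializations there.

A \emph{connection on $W$} is defined as in Section \ref{sec:review}, with one change: in place of an $SU(2)$-lift we take an orbifold $U(2)$-lift whose determinant is identified with the flat bundle $\alpha\otimes\mathbb C$.
Isomorphisms are required to have determinant one.
On the ends, this is a connection in the previous sense.
At each cone point the isotropy has order two and determinant $-1$, so it is conjugate to $\operatorname{diag}(1,-1)$.

Since $\pi$ is split, the form $F_A^\pi$ is defined on all of $W$; it equals $F_A$ on $X$.
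The facts recalled in Section \ref{sec:review} apply to the equation $(F_A^\pi)^+=0$ and its small perturbations.
Near a cone point there is no perturbation, and one works equivariantly on a ball.
A bubble there lifts to an instanton on $\R^4$, so its action is at least $1/2$.
The isotropy is the same for all connections, so the cone points contribute a constant to the index.
Hence (\ref{eq:monotone}) still holds, and such a bubble lowers the index by at least 4.

\begin{lemma}
\label{lem:free}
The map $A\mapsto A\otimes\alpha$ is a free involution on the set of isomorphism classes of connections on $W$ with given limits $a\in R_\pi(Y)$ and $b\in R_\pi(Y')$.
It preserves the equation $(F_A^\pi)^+=0$, with any additional holonomy perturbations on the ends.
\end{lemma}

\begin{proof}
Tensoring with $\alpha$ changes neither the determinant nor the adjoint connection.
It does not change the isomorphism class over an end or over $\R\times M_i$, since $\alpha$ is trivial there.
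So it preserves the limits and the equation.

An isomorphism $A\to A\otimes\alpha$ induces a parallel automorphism of the adjoint bundle.
On the incoming end it comes from a determinant-one automorphism of $A$, which is $\pm1$ because $a$ is irreducible.
So the automorphism of the adjoint bundle is the identity everywhere.
The isomorphism is then a nonzero parallel section of $\alpha\otimes\mathbb C$, and no such section exists.
\end{proof}

\subsection{Solutions of zero action}

Define the \emph{perturbed action}
\[
\kappa_\pi(A)=\frac1{8\pi^2}\int_W\tr(F_A^\pi\wedge F_A^\pi).
\]
We have $V\wedge V=0$, and the cross term integrates over each slice to a constant multiple of $\frac{d}{dt}f_\pi(A(t))$.
So $\kappa_\pi(A)-\kappa(A)$ depends only on the limits of $A$.
If $(F_A^\pi)^+=0$, then $\kappa_\pi(A)\ge0$, with equality exactly when $F_A^\pi=0$.

\begin{lemma}
\label{lem:flat}
For each $a\in R_\pi(Y)$, the solutions of $F_A^\pi=0$ with incoming limit $a$ form a single pair $\{A_a,A_a\otimes\alpha\}$.
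Their outgoing limit is $a^\tau$.
\end{lemma}

\begin{proof}
On $\R\times M_i$ and on the ends, the equation says that $A$ is constant in temporal gauge and is a perturbed flat connection on each slice.
On $X$ it says that $A$ is flat.
Since $\tilde\Delta$ is contractible, the pullback of $A$ to $\Sigma\times\tilde\Delta$ comes from the flat connection $\rho=a|_\Sigma$.
Thus to specify $A$ is to specify a lift of $\tau$ that preserves $\rho$, has order two, and has determinant $-1$.
By Lemma \ref{lem:tau}, the lifts with determinant $-1$ are $\pm i\tilde\tau$, and both have order two.
They are exchanged by tensoring with $\alpha$.
On the outgoing end, the restrictions of $a$ to $M_1$ and $M_2$ are glued by a scalar multiple of $\tilde\tau$, which gives $a^\tau$.
\end{proof}

\subsection{Regularity}

Let $A=A_a$.
All forms in this section are orbifold forms with values in the adjoint bundle.
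Let $H$ be the derivative of $V$ at $a$.
It takes 1-forms on $M_i$ to 2-forms on $M_i$, and $\int\tr(Hb\wedge b')$ is symmetric in $b$ and $b'$, because it is a multiple of the Hessian of $f_\pi$.
We define an operator $D$ on forms of degree at most two on $W$.
It equals $d_A$ on $X$ and on 0-forms.
On $\R\times M_i$ it is given by
\[
D(b+c\,dt)=d_A(b+c\,dt)+Hb,\qquad
D(dt\wedge\eta+\zeta)=d_A(dt\wedge\eta+\zeta)-dt\wedge H\eta,
\]
where $b$, $\eta$, and $\zeta$ have no $dt$ component.
On 1-forms, $D$ is the linearization of $A\mapsto F_A^\pi$.

We need three identities.
First, gauge invariance of $f_\pi$ gives $Hd_ac=[V,c]$ and $d_BV(B)=0$.
Differentiating the latter gives $d_aHb+[b\wedge V]=0$.
Together with $F_a=-V(a)$, these imply that $D^2=0$.
Second, on any region where $W$ and $A$ are products in the $t$ direction, the terms involving $H$ cancel in Cartan's formula:
\begin{equation}
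\label{eq:cartan}
\partial_t=D\iota_t+\iota_tD.
\end{equation}
Here $\iota_t$ denotes contraction with $\partial/\partial t$.
Third, the symmetry of $H$ shows that Stokes' formula holds on $W_T=\{|t|\le T\}$ for a 1-form $\beta$ and a 2-form $\theta$:
\begin{equation}
\label{eq:stokes}
\int_{W_T}\tr(D\beta\wedge\theta)-\int_{W_T}\tr(\beta\wedge D\theta)=\int_{\partial W_T}\tr(\beta\wedge\theta).
\end{equation}

\begin{lemma}
\label{lem:primitive}
Let $\theta$ be a form of degree one or two on $W$ that decays exponentially, together with its derivatives.
If $D\theta=0$, then $\theta=D\beta$ for a bounded form $\beta$.
\end{lemma}

\begin{proof}
Remove from $W$ the part of $X$ over the half-strip $[-1,\infty)\times[-1/2,1/2]$.
What remains is a product region that is preserved by backward translation in $t$.
On it we define $\beta_0=\int_{-\infty}^t\iota_t\theta$.
By (\ref{eq:cartan}) we have $D\beta_0=\theta$.
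Choose a cutoff function $\chi$ that vanishes near the removed set and equals 1 outside the part of $X$ over $[-2,\infty)\times[-3/4,3/4]$.
Then $\theta_1=\theta-D(\chi\beta_0)$ is a $d_A$-closed form supported over this larger half-strip.

Let $X_0$ be the part of $X$ over the rectangle $[-3,3]\times[-1,1]$.
Let $X_1$ be the part over the three sides of the rectangle other than $t=3$.
The space $X_1$ retracts onto $\Sigma$, and $X_0$ is the quotient of $\Sigma\times D^2$ by the involution.
So the restriction map $H^*(X_0)\to H^*(X_1)$ is the inclusion of the $\tilde\tau$-invariant subspace of $H^*(\Sigma;\Ad\rho)$.
By Lemma \ref{lem:tau} this is an isomorphism, and hence $H^*(X_0,X_1)=0$.
Since $\theta_1$ vanishes near $X_1$, we have $\theta_1=d_A\beta_1$ on $X_0$ for a form $\beta_1$ that vanishes near $X_1$.
Extending $\beta_1$ by zero, we obtain a primitive $\beta=\chi\beta_0+\beta_1$ of $\theta$ on $\{t\le3\}$.

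Extend $\iota_t\beta$ smoothly over the outgoing end so that it vanishes for $t\ge4$.
Extend the rest of $\beta$ by integrating $\partial_t\beta=D\iota_t\beta+\iota_t\theta$.
By (\ref{eq:cartan}), the form $D\beta-\theta$ is annihilated by $\iota_t$.
It is also annihilated by $D$, so it is independent of $t$, and thus zero.
The decay of $\theta$ implies that $\beta$ is bounded.
\end{proof}

\begin{theorem}
\label{thm:regular}
The solution $A_a$ is regular and has index zero.
\end{theorem}

\begin{proof}
We must show that the operator $d_A^*\oplus D^+:\Omega^1\to\Omega^0\oplus\Omega^+$ is invertible.
The limits of $A$ are irreducible and nondegenerate, so the operator is Fredholm, and elements of its kernel and cokernel decay exponentially.

Let $u$ be in the kernel.
Equation (\ref{eq:stokes}) gives $\int\tr(Du\wedge Du)=0$.
Since $Du$ is anti-self-dual, it vanishes.
By Lemma \ref{lem:primitive} we have $u=d_A\xi$ with $\xi$ bounded.
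Then $\|u\|^2=\langle\xi,d_A^*u\rangle=0$.

Let $(\xi,\theta)$ be in the cokernel, so that $d_A\xi+D^*\theta=0$.
The two terms are orthogonal because $D^2=0$, so both vanish.
Irreducibility gives $\xi=0$.
Since $\theta$ is self-dual, equation (\ref{eq:stokes}) shows that $D^*\theta=0$ is equivalent to $D\theta=0$.
By Lemma \ref{lem:primitive} we have $\theta=D\beta$ with $\beta$ bounded.
Letting $T\to\infty$ in (\ref{eq:stokes}) gives $\int\tr(\theta\wedge\theta)=0$, and so $\theta=0$.
\end{proof}

\subsection{The chain map}

Add small perturbations on the ends of $W$, as in Section \ref{sec:review}, to make all moduli spaces on $\R\times Y$, $\R\times Y'$, and $W$ regular.
These additional perturbations need not be split.
Let $\mathcal M_j(a,b)$ be the $j$-dimensional moduli space on $W$ with limits $a$ and $b$, divided by the involution of Lemma \ref{lem:free}.
Define
\[
\Phi:C(Y)\to C(Y'),\qquad \Phi(a)=\sum_b\#\mathcal M_0(a,b)\,b.
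\]
The involution extends freely to the compactified moduli spaces.
On a broken trajectory it acts only on the piece that lies on $W$.
So the ends of $\mathcal M_1(a,b)$ are counted by the coefficient of $b$ in $(\partial\Phi+\Phi\partial)(a)$, and $\Phi$ is a chain map over $\F$.
If $K$ is a link, indices of connections with the same limits agree mod 4, so $\Phi$ preserves the relative grading.

Theorem \ref{thm:main} from the Introduction now follows from:

\begin{theorem}
\label{thm:triangular}
If the additional perturbations are sufficiently small, then $\Phi$ is an isomorphism.
\end{theorem}

\begin{proof}
By (\ref{eq:monotone}), the number $8\kappa_\pi(A)-\ind A$ depends only on the limits $a$ and $b$ of $A$.
It is additive when we concatenate $A$ with paths of connections on $Y$ or $Y'$.
So there are real-valued functions $h$ on $R_\pi(Y)$ and $h'$ on $R_\pi(Y')$ such that
\[
8\kappa_\pi(A)-\ind A=h(a)-h'(b).
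\]
Applying this to $A_a$ and using Theorem \ref{thm:regular}, we find that $h'(a^\tau)=h(a)$.

Fix $a$ and $b$ with $h'(b)\ge h(a)$.
Take a sequence of additional perturbations tending to zero, and a corresponding sequence of points of $\mathcal M_0(a,b)$.
These all have $8\kappa_\pi=h(a)-h'(b)\le0$.
A subsequence converges to a broken solution of $(F_A^\pi)^+=0$, possibly with bubbles, that has the same total perturbed action.
Every piece of the limit has nonnegative action, and bubbles and nonconstant trajectories have positive action.
So there is no bubbling or breaking, and the limit satisfies $F_A^\pi=0$.
By Lemma \ref{lem:flat}, we have $b=a^\tau$, and the limit is $A_a$ or $A_a\otimes\alpha$.
Conversely, Theorem \ref{thm:regular} and the implicit function theorem give exactly one solution near each of these two connections.
These two solutions form one point of $\mathcal M_0(a,a^\tau)$.

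There are only finitely many pairs $(a,b)$, so for small perturbations
\begin{equation}
\label{eq:triangular}
\Phi(a)=a^\tau+\sum_{h'(b)<h'(a^\tau)}\#\mathcal M_0(a,b)\,b.
\end{equation}
Since $a\mapsto a^\tau$ is a bijection, the matrix of $\Phi$ is triangular with ones on the diagonal.
\end{proof}

The definition of $\Phi$ makes sense for any regular choice of metrics and perturbations.
Lemma \ref{lem:free} applies equally to families of such choices, and to composites of $W$ with ordinary cobordisms, over which we extend $\alpha$ trivially.
The usual continuation and gluing arguments therefore pass to the quotient by the involution.
It follows that $\Phi$ is a chain homotopy equivalence for every regular choice.
We also obtain:

\begin{lemma}
\label{lem:natural}
Let $S_i\subset[0,1]\times M_i$, for $i=1,2$, be tangle cobordisms that are products near $\Sigma$, $\omega$, and the nonintegral surface.
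Let $S:K_0\to K$ and $S':K_0'\to K'$ be their unions before and after mutation.
Let $\Phi_0$ and $\Phi$ be the mutation maps for $K_0$ and $K$.
Then $\Phi\circ C(S)$ and $C(S')\circ\Phi_0$ are defined by isomorphic cobordisms, and they are chain homotopic.
\end{lemma}

\begin{proof}
Each composite is obtained by inserting $S_i$ into the piece $\R\times M_i$ of $W$.
We pass from one to the other by translating $S_1$ and $S_2$ in the $t$ direction.
\end{proof}

\section{Applications to Conway mutation}

\subsection{Gradings and local coefficients}

Suppose $K=T_1\cup T_2$ is a knot in $S^3$, cut into two tangles by a Conway sphere.
The two tangles pair the four marked points in different ways.
So there are rational tangles $T_1^0$ and $T_2^0$, with the same pairings as $T_1$ and $T_2$, whose union $U$ is an unknot.
Rational tangles are preserved by the rotations used in mutation, so the mutant $U'$ is also an unknot.

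We can pass from $T_i^0$ to $T_i$ by crossing changes, each of which is realized by a pair of oriented saddles.
This gives cobordisms $S_i$ as in Lemma \ref{lem:natural}, where we put the base point in $M_1$ close to $\Sigma$.
The involution $\tau$ either preserves or reverses the orientations at all four marked points.
Thus
\begin{equation}
\label{eq:surfaces}
S:U\to K,\qquad S':U'\to K'
\end{equation}
are connected orientable cobordisms of the same genus.

\begin{proof}[Proof of Theorem \ref{thm:conway}]
Everything except the last statement is a special case of Theorem \ref{thm:main}.
The degree mod 4 of a cobordism is determined by the index of any connection on it, and it is additive under composition.
By Lemma \ref{lem:natural},
\[
\deg\Phi+\deg S=\deg S'+\deg\Phi_0.
\]
The degree of an orientable cobordism between knots in $S^3$ depends only on its Euler characteristic \cite[Section 4]{KM2}, so $\deg S=\deg S'$.
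The map $\Phi_0$ induces an isomorphism between two copies of the one-dimensional space $I^\natural(U;\F)$, so $\deg\Phi_0=0$.
Hence $\deg\Phi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
In \cite{KM4}, the unreduced theory is defined by adding a distant theta graph to the knot, and the reduced theory by inserting a bigon at the base point.
A small sphere around a vertex is nonintegral, so our construction applies.

With local coefficients, each solution on a cobordism is weighted by a Laurent monomial.
The exponents are curvature integrals over the facets of the singular set, with constant corrections for the framings; the facets need not be orientable.
The same definition applies on $W$, since the cone points are disjoint from the facets.
The integrands depend only on the adjoint connection and on the lifts of the meridional holonomies.
The bundle $\alpha$ is trivial on meridians, so $A$ and $A\otimes\alpha$ have the same weight.
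Thus $\Phi$ is defined with local coefficients.
Equation (\ref{eq:triangular}) continues to hold, with a monomial in place of each diagonal entry.
Monomials are units, so $\Phi$ is an isomorphism of complexes, and it remains one after any base change.

The ideal $z^\natural(K)$ is defined in \cite{KM5} in terms of any connected oriented cobordism $S$ from the unknot to $K$.
It is determined by the genus of $S$, the module $I^\natural(K;\Gamma)$, and the image of $I^\natural(S;\Gamma)$ in this module.
The number $f_r(K)$ is determined by the same data after base change to a valuation ring.
We use the cobordisms (\ref{eq:surfaces}), which have the same genus.
Since $\Phi_0$ induces an isomorphism, Lemma \ref{lem:natural} shows that $\Phi$ carries the image for $S$ onto the image for $S'$, over any base ring.
So the invariants of $K$ and $K'$ agree.
\end{proof}

\subsection{The spectral sequence}

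\begin{proof}[Proof of Theorem \ref{thm:spectral}]
Over $\F$, the pages from $E_2$ onward do not depend on the diagram \cite{BHL}.
Choose a diagram of $K$ with $N$ crossings in which the Conway sphere appears as a circle that misses the crossings, and use the mutated diagram for $K'$.
For each $v\in\{0,1\}^N$, the resolutions $K_v$ and $K_v'$ are mutants.

The spectral sequence comes from the cube filtration on the complex $\bigoplus_vC(K_v)$ of \cite[Section 6]{KM2}.
Each component of its differential counts solutions on a cobordism made of saddles, over a family of metrics.
The saddles lie over disjoint balls around the crossings, and the family is obtained by translating them independently in $t$, modulo overall translation.
The differential squares to zero because the codimension-one faces of this family are products of two families of the same kind.
These faces arise when the saddles separate into an earlier group and a later group.

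The part of $W$ that is not a product lies in $X$, away from these balls.
So it too can be translated independently, and we treat it as one more saddle.
This gives a cube of dimension $N+1$, two opposite faces of which are the cubes for $K$ and $K'$.
Whenever a cobordism contains the new piece, we divide its moduli spaces by the involution of Lemma \ref{lem:free}.
On each codimension-one face of the corresponding family, exactly one of the two factors contains the new piece, and the involution acts on that factor.
So the same count of ends shows that the differential on the larger cube squares to zero.

Its components in the new direction therefore form a filtered chain map from the cube for $K$ to the cube for $K'$.
The associated graded map is the direct sum of the maps $\Phi:C(K_v)\to C(K_v')$, each of which is a chain homotopy equivalence.
So the map is an isomorphism on $E_1$, and hence on every later page.
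\end{proof}

\subsection{Dehn surgery}

\begin{proof}[Proof of Corollary \ref{cor:surgery}]
We use the tubing construction of \cite{Ruberman1}.
Write $K=T_1\cup T_2$, and suppose first that $\tau$ exchanges the two ends of each arc of $T_i$.
Tubing the Conway sphere along these arcs gives a separating surface of genus two in the knot exterior.
The involution $\tau$ extends to a hyperelliptic involution of this surface, and mutation along it produces the exterior of $K'$ with the same meridian.

The involution acts as $-1$ on the first homology of the surface.
So the Mayer--Vietoris sequence gives an isomorphism between the first homology groups of the two exteriors that is compatible with the inclusions of the boundary torus.
Hence the longitude is also preserved.
Thus $S^3_{p/q}(K)$ and $S^3_{p/q}(K')$ are genus two mutants, and Theorem \ref{thm:main} applies.

Since $T_1$ and $T_2$ pair the marked points differently, this argument covers two of the three rotations of the Conway sphere.
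The third rotation is their composite.
\end{proof}

\section{Examples}

\subsection{The Conway knot}

The Conway knot $C$ is a mutant of the Kinoshita--Terasaka knot.
By Theorems \ref{thm:conway} and \ref{thm:spectral}, the two knots have the same mod 2 singular instanton homology and the same spectral sequence.
The Kinoshita--Terasaka knot is slice.
So Theorem \ref{thm:local} shows that $z^\natural(C)$ is the ideal of the unknot and that $f_r(C)=0$ for all $r$, even though $C$ is not slice \cite{Piccirillo}.

\subsection{A split link}
\label{ssec:split}

Let $T$ be a trefoil and $U$ an unknot.
Wehrli observed that the split links
\[
K=T\amalg T,\qquad K'=(T\#T)\amalg U
\]
are Conway mutants \cite{Wehrli1}.
Choose the base point on $K$ so that it is carried to $T\#T$, and let $\Bbbk$ be a field of characteristic different from two.
Over $\Bbbk$, the reduced and unreduced Khovanov homology of $T$ have dimensions 3 and 4.
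So the spectral sequence gives
\[
\dim I^\natural(K;\Bbbk)\le3\cdot4=12.
\]
The knot $T\#T$ is alternating with determinant 9, so $I^\natural(T\#T)$ has rank 9, and by excision adding a split unknot doubles the rank \cite{KM2}.
Thus
\[
\dim I^\natural(K';\Bbbk)\ge18.
\]
Hence two is the only characteristic in which $I^\natural$ is invariant under all Conway mutations of links.

\end{document}
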